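\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\F}{\mathbb{F}_2}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\title{Groups with Transcendental Minimal Growth Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every sufficiently large real number $\lambda$, we construct a finitely generated group whose minimal growth rate, the infimum of its exponential growth rates over all finite generating sets, equals $\lambda$. In particular, this invariant can be transcendental. The groups are semidirect products of infinitely generated right-angled Coxeter groups with a free group. The number $\lambda$ is encoded digit by digit in commutation relations, following an idea of Frettl\"oh, Garber and Ma\~nibo from the theory of substitution tilings. Arbitrary generating sets are controlled by means of initial monomials in the group algebra over $\F$.
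\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G$ be a group with a finite generating set $S$, and let $B_S(n)$ be the set of products of at most $n$ elements of $S^{\pm1}$. The \emph{growth rate} $\omega(G,S)=\lim_n|B_S(n)|^{1/n}$ depends on $S$. An invariant of the group itself is the \emph{minimal growth rate}
\[
\omega(G)=\inf_S\,\omega(G,S),
\]
whose logarithm is also called the entropy of $G$; see \cite{Gro,GH,Har}. It is hard to compute, because a lower bound has to hold for all generating sets at once. As far as we know, every value determined so far is an algebraic number.

We show that this is no general restriction: the set of minimal growth rates contains a half-line.

\begin{thm}\label{thm:all}
There is a constant $\lambda_0$ such that, for every real number $\lambda\geq\lambda_0$, there is a finitely generated group $G$ with $\omega(G)=\lambda$. The infimum defining $\omega(G)$ is attained.
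\end{thm}

\begin{cor}\label{cor:trans}
The minimal growth rate of a finitely generated group takes continuum many values. In particular, it can be transcendental.
\end{cor}

Our groups $G_D$ are quotients of the free product of a free group $Q$ and an elementary abelian $2$-group with basis $A$. They depend on a set $D$ of commutation relations, which we call \emph{digits}; see Section~\ref{sec:constr}. The next result reduces the infimum over all generating sets to an infimum over the bases of $Q$, whatever the digits are.

\begin{thm}\label{thm:reduction}
Let $\lambda$ be sufficiently large, and let $G_D$ be a group as in Definition~\ref{def:group}. If $S$ is a finite generating set with $\omega(G_D,S)<\lambda$, then $Q$ has a basis $X'$ such that
\[
|B_S(n)|\geq|B_{X'\cup A}(n)|\qquad\text{for all }n.
\]
\end{thm}

Minimal growth rates are known exactly in few cases. The free group of rank $k$ has $\omega=2k-1$ \cite{Gro}. Mann \cite{Mann} and Bucher and Talambutsa \cite{BT1,BT2} treated certain free and amalgamated products, Baumslag--Solitar groups and lamplighter groups. Wilson \cite{Wil} found groups of exponential growth with $\omega(G)=1$, and Sauer and Schesler \cite{SS} recently found a finitely presented one. For non-elementary hyperbolic groups, Fujiwara and Sela \cite{FS} proved that the infimum is attained. It is then algebraic, as the growth series are rational, but its value is hard to find even for surface groups; see \cite{FKT}.

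More is known about the possible values once a metric is fixed. Answering a question of Grigorchuk and de la Harpe \cite{GH}, Erschler \cite{Ers} showed with small cancellation groups that $\omega(G,S)$ takes continuum many values. This is the earlier work closest to ours; see \cite{KP} for other parameters of Cayley graphs, and \cite{CLWY} for growth rates of subgroups in an ambient metric. These results do not concern the infimum over $S$, for which the corresponding problem reads as follows.

\begin{ques}\label{ques}
Can $\omega(G)$ be transcendental? Is the set of minimal growth rates of finitely generated groups uncountable, and does it contain an interval?
\end{ques}

Theorem~\ref{thm:all} gives a positive answer to all three parts. It does not describe the whole set: our $\lambda_0$ is enormous, and below it we obtain only a density statement (Corollary~\ref{cor:dense}).

The guiding idea comes from the work of Frettl\"oh, Garber and Ma\~nibo \cite{FGM} on tilings with transcendental inflation factor. They store a sequence $(a_i)_i$ in a substitution on an infinite alphabet, so that the inflation factor is determined by the solution $\mu$ of
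\begin{equation}\label{eq:FGM}
\frac1\mu=\sum_{i\geq0}a_i\mu^i .
\end{equation}
They then prescribe $\mu$ and produce the $a_i$ by a greedy expansion. For our groups, the reciprocal of the growth rate solves an equation of the same form. Two new difficulties arise. A finitely generated group has no infinite alphabet, so the digits must be relations, and relations do not enter Eq.~\eqref{eq:FGM} linearly. Moreover, another generating set could make long relations short and so destroy the expansion. Theorem~\ref{thm:reduction} is what allows us to rule this out. Its proof refines the observation of Grigorchuk \cite{Gri} that the powers of the augmentation ideal bound the growth from below for every generating set.

Section~\ref{sec:prelim} collects the facts on right-angled Coxeter groups that we need and introduces initial monomials. In Section~\ref{sec:constr}, we define the groups $G_D$ and prove Theorem~\ref{thm:reduction}. In Section~\ref{sec:rate}, we derive the equation for the growth rate, estimate the effect of a digit from both sides, and deduce Theorem~\ref{thm:all}. Section~\ref{sec:finite} treats finitely generated right-angled Coxeter groups, whose minimal growth rates turn out to be dense in $[1+\sqrt5,\infty)$. Section~\ref{sec:remarks} lists what remains open.

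\section{Right-angled Coxeter groups and their group algebras}\label{sec:prelim}

\subsection{Words and walks}

Let $\Gamma$ be a simple graph, possibly infinite. The \emph{right-angled Coxeter group} $W=W(\Gamma)$ is generated by the vertices of $\Gamma$, subject to $v^2=1$ for all $v$ and $vv'=v'v$ for adjacent $v,v'$. Throughout, ``adjacent'' refers to the graph. A word in the vertices is \emph{reduced} if any two equal letters are separated by a different letter that is not adjacent to them. Two words are \emph{equivalent} if they differ by a series of swaps of consecutive adjacent letters. We use two standard facts; see \cite[Sec.~3.4]{Dav} for the first, which is due to Tits.
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} Every $w\in W$ is represented by a reduced word, unique up to equivalence. The reduced words are the shortest representatives. Their length is denoted by $\ell(w)$.
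\item\label{W2} Two words are equivalent if and only if each letter occurs equally often in both and, when the occurrences of each letter are matched in order, any two occurrences of non-adjacent letters come in the same order in both.
\end{enumerate}
A non-reduced word contains two equal letters with only their neighbours in between. Deleting these two does not change the element represented.

Now let $Q$ be a free group of finite rank and $A$ a finite set. Suppose that $\Gamma$ has vertex set $Q\times A$ and is invariant under left translation by $Q$. We call the vertex $(q,a)$ a \emph{lamp} with \emph{site} $q$ and \emph{colour} $a$, and identify $a$ with $(1,a)$. Put
\[
G=W\rtimes Q,
\]
with projection $\pi\colon G\to Q$. For every basis $X$ of $Q$, the set $X\cup A$ generates $G$.

Given a word $v_1\cdots v_m$ in the lamps and $q\in Q$, the associated \emph{walk} in the Cayley tree of $(Q,X)$ follows geodesics from $1$ through the sites of $v_1,\dots,v_m$ to $q$. These points are its \emph{stops}. Let $\tau(wq)$ be the least number of steps of such a walk, over all words representing $w$. Deleting letters does not lengthen the walk, so the minimum is attained on a reduced word. A word in $X^{\pm1}\cup A$ describes a path in the tree with lamps read along the way. Hence, as for wreath products \cite{Par}, the word length with respect to $X\cup A$ is
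\begin{equation}\label{eq:length}
|wq|=\ell(w)+\tau(wq).
\end{equation}

\subsection{Initial monomials}

In the group algebra $\F[W]$, put $\xi_v=v+1$. Then $\xi_v^2=0$, and $\xi_v$ commutes with $\xi_{v'}$ when $v,v'$ are adjacent. Thus $\xi_{v_1}\cdots\xi_{v_m}$ vanishes if $v_1\cdots v_m$ is not reduced. Otherwise it depends only on $w=v_1\cdots v_m$, and we denote it by $\xi_w$. Since $\xi_w$ is the sum of $w$ and shorter elements, the \emph{monomials} $\xi_wq$ form a basis of $\F[G]$. A product of monomials is a monomial or zero.

Fix a left-invariant total order on $Q$ and a total order on $A$. Order the lamps first by colour and then by site. The \emph{degree} of $\xi_wq$ is the multiset of letters of a reduced word for $w$. We order finite multisets first by size. For equal sizes, the smaller multiset is the one with more copies of the least lamp at which they differ. This total order is compatible with addition and with the action of $Q$.

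We say that $f\in\F[G]$ has \emph{initial monomial} $\xi_wq$ if $f$ is the sum of $\xi_wq$ and of monomials $\xi_{w'}q$, with the same $q$, of strictly larger degree. For a finite generating set $S$, a monomial is \emph{$S$-initial} if it is the initial monomial of an element in the linear span of $B_S(1)$.

\begin{lem}\label{lem:count}
The number of distinct non-zero products of at most $n$ $S$-initial monomials is at most $|B_S(n)|$.
\end{lem}

\begin{proof}
If $f$ and $f'$ have initial monomials $m$ and $m'$ with $mm'\neq0$, then $ff'$ has initial monomial $mm'$, by the compatibility of the order. So each product in the statement is the initial monomial of an element in the span of $B_S(n)$. Elements with distinct initial monomials are linearly independent, as one sees from the least degree in a linear relation. The span has dimension $|B_S(n)|$.
\end{proof}

The abelianization of $W$ is the $\F$-vector space with the lamps as basis. Write $[w]$ for the class of $w$. Let $L(S)$ be the set of lamps that occur as the least lamp in the support of a non-zero vector in the span of $\{[w]\colon w\in S\cap W\}$. By Gaussian elimination, $|L(S)|$ is the dimension of this span.

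\begin{lem}\label{lem:initial}
The following monomials are $S$-initial.
\begin{enumerate}[label={\rm(\roman*)}]
\item Every $q\in\pi(S^{\pm1})$.
\item Every $\xi_v$ with $v\in L(S)$.
\item Some $\xi_vq$, whenever $S^{\pm1}$ contains elements $wq$ and $w'q$ with $[w]\neq[w']$.
\end{enumerate}
\end{lem}

\begin{proof}
Expanding $w=\prod_i(1+\xi_{v_i})$ shows that $w$ has constant term $1$ and linear term $[w]$. For (i), take an element $wq\in S^{\pm1}$. For (ii), take a suitable sum of elements $w+1$ with $w\in S\cap W$. For (iii), take $wq+w'q$.
\end{proof}

A \emph{piece} is a non-empty word, either in $S^{\pm1}$ or in $S$-initial monomials. Given $0<\mu<1$, a piece of length $n$ has \emph{weight} $\mu^n$.

\begin{lem}\label{lem:pieces}
Consider a finite family of pieces over the same one of these two alphabets, of total weight at least $1$. If different finite sequences of these pieces have different non-zero products, then $\omega(G,S)\geq1/\mu$.
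\end{lem}

\begin{proof}
The number of sequences of total length at most $n$ is at most $|B_S(n)|$, directly or by Lemma~\ref{lem:count}. Their generating series, by total length, diverges at $\mu$.
\end{proof}

\section{The group construction and its generating sets}\label{sec:constr}

\subsection{Digits}

Put $M=10^{80}$ and $d=4M$. From here to the end of Section~\ref{sec:rate}, $Q$ is the free group of rank $d$ with basis
\[
X=\{x_{m,\varepsilon},\,y_{m,\varepsilon}\colon 1\leq m\leq M,\ \varepsilon\in\{0,1\}\},
\]
and $\rho$ is the metric on its Cayley tree. Let $P_1=X$. For $i\geq2$, with $\varepsilon$ the parity of $i$, let $P_i$ consist of the $M$ elements
\[
x_{m,\varepsilon}^{\,i}\quad\text{if }i\in\{2,3\},\qquad\qquad
x_{m,\varepsilon}^{\lceil i/2\rceil}\,y_{m,\varepsilon}^{\lfloor i/2\rfloor}\quad\text{if }i\geq4 .
\]
The elements of $P_i$ have length $i$. Put $P=\bigcup_{i\geq1}P_i$.

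\begin{lem}\label{lem:positions}
The set $P$ has the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item No element of $P_i$ with $i\geq2$ belongs to a basis of $Q$.
\item If $g,g'\in P^{\pm1}$ are distinct and $g'$ is within distance $k$ of the geodesic $[1,g]$, then $|g'|\leq2k+3$.
\end{enumerate}
\end{lem}

\begin{proof}
The quotient of $Q$ by the normal closure of a basis element is free. For $x^2$ and $x^3$, the quotient has torsion. For $x^ay^b$ with $a,b\geq2$, it contains $\langle x,y\mid x^ay^b\rangle$, which is non-abelian with non-trivial centre. This proves (i).

For (ii), we may assume $|g'|\geq4$. Then $g'$ has two syllables, and its first syllable determines it among the two-syllable elements of $P^{\pm1}$. So the common prefix of $g$ and $g'$ lies within the first syllable of $g'$. Hence $k\geq\lfloor|g'|/2\rfloor$.
\end{proof}

Let $\lambda$ be large and put $\mu=1/\lambda$. Let $A=U\sqcup V\sqcup Z$ be a finite set, and write
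\[
Y=U\cup V,\qquad\kappa=(1+\mu)^{|Y|},\qquad\zeta=(1+\mu)^{|Z|}.
\]
The \emph{digits of level} $i\geq1$ are the elements of $E_i=U\times P_i\times V$. We also put $E_0=U\times X^{-1}\times V$. Let $D$ be a set of such triples. We impose three conditions.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $|U|=|V|=\lceil2\lambda\rceil$.
\item\label{A2} $|2d\mu\kappa\zeta-1|\leq\sqrt\mu$.
\item\label{A3} $E_0\subseteq D\subseteq\bigcup_{i\geq0}E_i$.
\end{enumerate}
All asymptotic notation refers to $\lambda\to\infty$ and is uniform in all other choices. Recall that $d$ is an absolute constant. By \ref{A1}, we have $\kappa\to e^4$, so we may assume that $\kappa<60$ and $2d\mu\kappa<1/2$.

\begin{definition}\label{def:group}
For data satisfying \ref{A1}--\ref{A3}, let
\[
G_D=\big\langle X\cup A\ \big|\ a^2,\ [a,a']\ \text{ for }a,a'\in A,\quad[u,gvg^{-1}]\ \text{ for }(u,g,v)\in D\big\rangle .
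\]
\end{definition}

Equivalently, $G_D=W(\Gamma_D)\rtimes Q$, where $\Gamma_D$ joins any two distinct lamps with the same site, and joins $(q,u)$ to $(qg,v)$ for $(u,g,v)\in D$. A \emph{$Z$-lamp}, meaning one with colour in $Z$, is adjacent to no lamp at another site.

\subsection{Arbitrary generating sets}

Condition \ref{A2} says that the words consisting of one element of $X^{\pm1}$ followed by a subset of $A$ have total weight close to $1$. Losing one generator from $A$ changes this weight only by a factor $1+\mu$. Gaining one more way of separating two subsets increases it by a constant. We show that a generating set which does not look standard always gains more than it loses.

\begin{proof}[Proof of Theorem~\textnormal{\ref{thm:reduction}}]
Assume that $\omega(G_D,S)<\lambda$. Order $A$ so that $Z$ precedes $Y$, and put $r=|A|$ and $L=L(S)$. Let $\alpha\colon G_D\to\F^A$ be the homomorphism that kills $Q$ and sends each lamp to its colour. Let $j$ be the codimension of the span of $\alpha(S\cap W)$. Then $|L|\geq r-j$. As the $Z$-lamps come first in the order, their number in $L$ is the dimension of the projection of the span of $[S\cap W]$ to the coordinates of the $Z$-lamps. This number is therefore at least $|Z|-j$.

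\medskip
\emph{Step 1: $j\leq2d$.} Suppose that $j\geq2d+1$. Choose $w_1,\dots,w_{r-j}\in S\cap W$ and $s_1,\dots,s_j\in S^{\pm1}\setminus W$ whose images under $\alpha$ form a basis. Passing to inverses, we may assume that $\pi(s_i)>1$ for all $i$.

In the quotient $G_D/[W,W]=\F[Q]^A\rtimes Q$, the components $f_1,\dots,f_r\in\F[Q]^A$ of these elements are left linearly independent over $\F[Q]$. Indeed, let $\mathfrak a$ be the augmentation ideal. The augmentations of the $f_i$ form a basis of $\F^A$. So a relation $\sum c_if_i=0$ with all $c_i\in\mathfrak a^n$ has all $c_i\in\mathfrak a^{n+1}$. Moreover, $\bigcap_n\mathfrak a^n=0$, since $Q$ is residually a finite $2$-group.

Take as pieces the words $w_Js_i$, where $w_J$ is the ordered product over a subset $J\subseteq\{1,\dots,r-j\}$. In a sequence of pieces, the images in $Q$ of the partial products increase strictly. By linear independence, the full product determines, for each generator, the set of these images at which it was used. So it determines the sequence.

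The total weight is $j\mu(1+\mu)^{r-j}$, a log-concave function of $j$. At $j=2d+1$ it tends to $(2d+1)/(2d)$ by \ref{A2}. At $j=r$ it equals $r\mu\geq\log(\kappa\zeta)$, which tends to infinity. So it exceeds $1$ on the whole range, and Lemma~\ref{lem:pieces} gives a contradiction.

\medskip
\emph{Step 2: almost all of $L$ sits at one site.} There are at least $|Z|-2d\geq3\lambda$ $Z$-lamps in $L$. Suppose the sites can be split into two classes, each carrying at least $\lambda$ of them. The pieces $\xi_v\xi_{v'}$, with $v$ and $v'$ such lamps from the first and second class, have total weight at least $1$. In their concatenations, no two consecutive lamps are equal or adjacent. These words are thus reduced and pairwise inequivalent, and Lemma~\ref{lem:pieces} gives a contradiction.

If every site carried fewer than $\lambda$ of these lamps, collecting sites one by one would produce such a splitting. Hence some site carries at least $\lambda$ of them, and all others together carry fewer than $\lambda$. Conjugating $S$ by an element of $Q$ translates $L$ and preserves $j$ and $|B_S(n)|$. So we may assume that this site is $1$.

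Let $A_1$ be the set of colours $a$ with $(1,a)\in L$, and call the other lamps of $L$ \emph{stray}. Let $A'$ be $A_1$ with at most one colour removed. A \emph{block} is a subset $J\subseteq A'$ that meets $Z$, and it is \emph{pure} if $J\subseteq Z$. Put $\xi_J=\prod_{a\in J}\xi_a$. Let $\beta$ and $\beta_0$ be the sums of $\mu^{|J|}$ over all blocks and over all pure blocks, respectively. Then
\begin{equation}\label{eq:pure}
\mu\beta_0\geq\mu\big(\zeta(1+\mu)^{-\lambda-2d-1}-1\big)=\frac{1}{2de^5}+o(1)>\frac1{400d}.
\end{equation}
No stray lamp is adjacent to a lamp of a pure block. So different sequences of pieces $\xi_v\xi_J$, with $v$ stray and $J$ pure, have different non-zero products. By Lemma~\ref{lem:pieces} and Eq.~\eqref{eq:pure}, there are fewer than $400d$ stray lamps. Therefore $|A_1|\geq r-402d$, and
\begin{equation}\label{eq:blocks}
\mu\beta\geq\mu\big(\kappa\zeta(1+\mu)^{-402d-1}-\kappa\big)=\frac1{2d}+o(1).
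\end{equation}

\medskip
\emph{Step 3: there are no additional separators.} The set $\Sigma=\pi(S^{\pm1})\setminus\{1\}$ is symmetric and generates $Q$, so $|\Sigma|\geq2d$. A \emph{marker} is an $S$-initial monomial $\xi_vq_0$ such that $q_0$ and the site of $v$ are not both equal to $1$. We claim that $|\Sigma|=2d$ and that there is no marker.

Suppose otherwise. If markers exist, fix one, and let $A'$ be $A_1$ without the colour of $v$. If not, let $A'=A_1$. Consider the pieces
\[
q\,\xi_J\quad(q\in\Sigma,\ J\text{ a block})\qquad\text{and}\qquad(\xi_vq_0)\,\xi_J\quad(J\text{ a pure block}),
\]
the second kind only if there is a marker. Each has length $1+|J|$. By Eqs.~\eqref{eq:pure} and \eqref{eq:blocks}, their total weight exceeds $1$. To reach a contradiction, it remains to show that different sequences have different non-zero products.

Multiply each product on the left by $\xi_{J_0}$, for a fixed pure block $J_0$. The resulting word in the lamps lists blocks $J_0,\dots,J_m$, translated to sites $p_0=1,p_1,\dots,p_m$. The \emph{marker lamp} $p_{l-1}v$ is inserted before $J_l$ whenever the $l$th piece is of the second kind. Marker lamps are recognized by their colour. We show that this word is reduced and that its equivalence class determines the sequence.

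Call the $Z$-lamps of the blocks \emph{anchors}. If $q_0=1$, call the marker lamps anchors too. The anchors of one block form a \emph{cluster}, and so does each marker lamp that is an anchor. Two consecutive clusters have different sites, and at least one of them consists of $Z$-lamps. So no lamp of one is adjacent to a lamp of the other. By \ref{W2}, the equivalence class determines the clusters and their order. It thus determines the sites $p_l$, the sets $J_l\cap Z$ and, if $q_0=1$, the kind of each piece.

Define the \emph{rank} of any other letter as the number of blocks before it whose site differs from its own. Each such block contains a $Z$-lamp not adjacent to the letter, so the rank is an invariant of the equivalence class. We check that two different places at which the same lamp could occur have different ranks.
\begin{itemize}
\item A lamp with colour in $A'\cap Y$ occurs only in pieces of the first kind. The block just before the later of the two places therefore has a different site.
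\item If $q_0\neq1$, consecutive blocks always have different sites. Two places $l<l'$ for the same marker lamp have $p_{l-1}=p_{l'-1}$, so $l'\geq l+2$. The blocks $J_l$ and $J_{l+1}$ lie between them, and at least one is not at the site of that lamp.
\end{itemize}
So a lamp and its rank determine its place, and the sequence is recovered. The word is reduced, since equal anchors are separated by the cluster following the first of them, and other equal letters have different ranks. This proves the claim.

\medskip
\emph{Step 4: conclusion.} Any $d$ generators of $Q$ form a basis, so $\Sigma=X'^{\pm1}$ for a basis $X'$. As there is no marker, Lemma~\ref{lem:initial}(iii) shows that elements of $S^{\pm1}\setminus W$ with the same image in $Q$ have the same image under $\alpha$. Hence, in the quotient $\F^A\times\F^d$ of $G_D$, the set $S\setminus W$ spans at most $d$ dimensions. It follows that $j=0$ and $|L|\geq r$. A stray lamp would give a marker, so $L=\{1\}\times A$.

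Thus all elements of $X'^{\pm1}$ and all $\xi_a$ with $a\in A$ are $S$-initial. Take $wq\in B_{X'\cup A}(n)$ and a shortest word for it, and replace each letter $a\in A$ by $\xi_a$. The product is $\xi_wq$, because the lamps of a shortest word form a reduced word. Lemma~\ref{lem:count} now gives $|B_S(n)|\geq|B_{X'\cup A}(n)|$.
\end{proof}

\section{Growth rate}\label{sec:rate}

We now choose $Z$ and $D$ so that the standard generating set has growth rate exactly $\lambda$, and so that no other basis of $Q$ does better. We assume \ref{A1} and \ref{A3}. Condition \ref{A2} will be verified at the end.

Let $H_D$ be the subgroup of $G_D$ generated by $Q$ and $Y$. It is the group of Section~\ref{sec:prelim} for the restriction of $\Gamma_D$ to $Q\times Y$, and it does not depend on $Z$. For a basis $X'$ of $Q$, put
\[
F(D,X')=\sum_{h\in H_D}\mu^{|h|},\qquad F(D)=F(D,X),
\]
with lengths taken with respect to $X'\cup Y$. An element with $\tau(h)=n$ is described by a walk of $n$ steps and by a subset of $Y$ at each of its $n+1$ visits. So Eq.~\eqref{eq:length} gives
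\begin{equation}\label{eq:tail}
\sum_{\tau(h)=n}\mu^{|h|}\leq\kappa\,(2d\mu\kappa)^n ,
\end{equation}
and $F(D,X')$ is finite. The next result is a case of the formula for growth series of amalgams \cite{Alo}; we include the short argument.

\begin{prop}\label{prop:rate}
Put $F_*=\kappa+\kappa/(\zeta-1)$. If $F(D,X')\geq F_*$, then $\omega(G_D,X'\cup A)\geq\lambda$. If $F(D,X')=F_*$, then $\omega(G_D,X'\cup A)=\lambda$.
\end{prop}

\begin{proof}
With $K=\langle Y\rangle$, the presentation shows that $G_D=H_D*_K(K\times\langle Z\rangle)$. Let $R$ be the set of $wq\in H_D$ for which $w$ is the shortest element of $Kw$. Since $K$ is a standard parabolic subgroup, $R$ is a right transversal of $K$, and $\ell(kw)=\ell(k)+\ell(w)$ for $k\in K$ and $wq\in R$. Lamps at the starting site cost no steps, so $\tau(kh)=\tau(h)$. Hence $|kh|=|k|+|h|$ for $k\in K$ and $h\in R$.

Every element of $G_D$ has a unique normal form $h_0z_1h_1\cdots z_mh_m$ with $h_0\in H_D$, $1\neq z_l\in\langle Z\rangle$ and $h_1,\dots,h_m\in R$, where $h_l\neq1$ for $0<l<m$. Any word is brought to this form by moving factors from $K$ to the left and merging neighbours when a factor becomes trivial. These operations do not increase the sum of the lengths of the factors. So this sum, for the normal form, is the word length.

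Write $R(x)=\sum_{h\in R}x^{|h|}$, so that $R(\mu)=F(D,X')/\kappa$. For $0<x\leq\mu$, it follows that the growth series of $G_D$ converges at $x$ if and only if
\[
\Theta(x):=\big((1+x)^{|Z|}-1\big)\big(R(x)-1\big)<1 .
\]
The function $\Theta$ is strictly increasing, and $\Theta(\mu)-1$ has the sign of $F(D,X')-F_*$. The radius of convergence of the growth series is the reciprocal of the growth rate, which gives both claims.
\end{proof}

If we write $\Theta(x)=x\sum_ia_ix^i$, the condition $\Theta(\mu)=1$ becomes Eq.~\eqref{eq:FGM}. To solve it for $D$, we first examine the terms with $\tau\leq2$.

\begin{lem}\label{lem:low}
For large $\lambda$, the following hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item $F(D)=\kappa+2d\mu\kappa^2+O(\mu^2)$.
\item $F(E_0)-F(E_0\cup E_1)\geq10d\mu^2\kappa^2$.
\item $F(D,X')\geq F(D)$ for every basis $X'$ of $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
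Work with a basis $X'$. Consider the elements $wq$ with $\tau(wq)=|q|=n$. Their lamps lie on the geodesic $[1,q]$, and they correspond bijectively to the choices of $q$ and of a subset of $Y$ at each of its $n+1$ vertices. For $n=0,1,2$, they contribute $\kappa$, $2d\mu\kappa^2$ and $2d(2d-1)\mu^2\kappa^3$.

The remaining elements with $\tau\leq2$ are $k\cdot sk_Js^{-1}\cdot k'$, where $k,k'\in K$, $s\in X'^{\pm1}$, and $k_J$ is the product of a non-empty set $J\subseteq Y$. The element determines $s$ and $J$. Let $C(s,J)$ be the set of $a\in Y$ such that $(1,a)$ is adjacent to all lamps of $\{s\}\times J$. We can move these colours from $k'$ into $k$, after which $k$ and $k'$ are unique by \ref{W1} and \ref{W2}. So the pair $(s,J)$ contributes $\mu^{2+|J|}\kappa^2(1+\mu)^{-|C(s,J)|}$. Put
\[
\Delta_D(s)=\sum_{\emptyset\neq J\subseteq Y}\mu^{|J|}\big(1-(1+\mu)^{-|C(s,J)|}\big).
\]
This number depends on $s$ and $D$ but not on the basis. Together with Eq.~\eqref{eq:tail}, we obtain
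\begin{equation}\label{eq:expansion}
F(D,X')=\kappa+2d\mu\kappa^2+\mu^2\kappa^2\Big(2d(2d\kappa-1)-\sum_{s\in X'^{\pm1}}\Delta_D(s)\Big)+O(\mu^3).
\end{equation}
As $0\leq\Delta_D(s)\leq\kappa$, this proves (i).

Put $\eta=(\sqrt\kappa-1)(1-1/\sqrt\kappa)$, which tends to $e^2-2+e^{-2}>5.5$. Let $s\in X^{\pm1}$. For $D=E_0$, the non-empty subsets $J$ of one of the sets $U,V$ have the other set as $C(s,J)$, and all other $J$ have $C(s,J)=\emptyset$. Thus $\Delta_{E_0}(s)=\eta$. For $D=E_0\cup E_1$, the same holds for the subsets of both $U$ and $V$, so $\Delta_D(s)=2\eta$. This gives (ii).

For general $D$, we have $\Delta_D(s)\geq\eta$ on $X^{\pm1}$ by \ref{A3}. On $X'^{\pm1}\setminus X^{\pm1}$, we have $\Delta_D(s)=0$, since such an $s$ is not in $P^{\pm1}$ by Lemma~\ref{lem:positions}(i). If $X'^{\pm1}\neq X^{\pm1}$, Eq.~\eqref{eq:expansion} gives $F(D,X')-F(D)\geq\eta\mu^2\kappa^2-O(\mu^3)>0$. Otherwise the two sums coincide.
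\end{proof}

From now on, we use only the basis $X$. For $D\subseteq D'$, the group $H_{D'}$ is a quotient of $H_D$. Choose a shortest preimage of each element of $H_{D'}$, and call all other elements of $H_D$ \emph{redundant}. Then
\begin{equation}\label{eq:redundant}
F(D)-F(D')=\sum_{h\text{ redundant}}\mu^{|h|}.
\end{equation}
The next two lemmas show that a whole level of digits outweighs any single digit of the level before it.

\begin{lem}\label{lem:level}
If $i\geq1$ and $D\cap E_{i+1}=\emptyset$, then $F(D)-F(D\cup E_{i+1})\geq M(i+1)\mu^{2i+2}$.
\end{lem}

\begin{proof}
Take $(u,g,v)\in E_{i+1}$ and one of the $i+2$ factorizations $g=g'g''$ without cancellation. The lamps $a=(g'^{-1},u)$ and $b=(g'',v)$ determine these choices. The elements $ab$ and $ba$ are distinct in $H_D$, have length $2i+4$, and become equal in the quotient. So at least one of them is redundant. This gives $M(i+2)|U||V|$ redundant elements of length $2i+4$, and $|U||V|\geq\mu^{-2}$.
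\end{proof}

\begin{lem}\label{lem:digit}
For large $\lambda$, and for all $i\geq1$, all $D$ and all $e\in E_i$, one has
\[
F(D)-F(D\cup\{e\})\leq M(i+1)\mu^{2i+2}.
\]
\end{lem}

\begin{proof}
Write $\Gamma=\Gamma_D$ and $\Gamma'=\Gamma_{D\cup\{e\}}$. In distances, we identify a lamp with its site. Let $h=wq$ be redundant. Choose a $\Gamma$-reduced word $\mathbf v$ for $w$ whose walk has $n=\tau(h)$ steps, and put $k=n-2i$. We first show that $\mathbf v$ contains lamps $a,b$, joined by an edge coming from $e$, with the following properties. Here $I$ is the geodesic between $a$ and $b$, which has length $i$.
\begin{enumerate}[label={\rm(\alph*)}]
\item $k\geq0$, $\rho(1,I)\leq k$ and $\rho(1,q)\leq k$.
\item All stops of the walk lie in the union $N$ of the balls of radius $2k+3$ around $1$, $a$ and $b$.
\end{enumerate}
Call a letter \emph{linked} if it is equal or $\Gamma'$-adjacent to $a$ or to $b$. By Lemma~\ref{lem:positions}(ii), a linked letter within distance $k$ of $I$ lies in $N$.

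Suppose first that $\mathbf v$ is not $\Gamma'$-reduced. Then it contains two copies of a lamp $a$ with only $\Gamma'$-neighbours of $a$ in between. One of these, say $b$, is not a $\Gamma$-neighbour of $a$. The part of the walk between the two copies is closed and passes through $b$. If it visits $c$, it has at least $2i+2\rho(c,I)$ steps. So $k\geq0$, and the letters in between, which are linked, lie within $k$ of $I$. The rest of the walk has at most $k$ steps in total. This gives (a) and (b).

Suppose now that $\mathbf v$ is $\Gamma'$-reduced. Let $h_0\neq h$ be the chosen preimage of the image of $h$. Take a $\Gamma$-reduced word $\mathbf v_0$ for it whose walk has $n_0=\tau(h_0)$ steps. This word is $\Gamma'$-reduced, since $h_0$ is a shortest preimage. So $\mathbf v$ and $\mathbf v_0$ are $\Gamma'$-equivalent, and $n_0\leq n$ by Eq.~\eqref{eq:length}. They are not $\Gamma$-equivalent. By \ref{W2}, there are occurrences $a,b$, adjacent in $\Gamma'$ but not in $\Gamma$, such that $a$ precedes $b$ in $\mathbf v$ and follows it in $\mathbf v_0$. Again by \ref{W2}, a letter that is not linked either precedes both $a$ and $b$ in both words, or follows both in both words.

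Let $c$ be the starting point $1$, or a letter that precedes $a$ and $b$ in both words. Then
\begin{equation}\label{eq:twowalks}
\begin{aligned}
n&\geq\rho(1,c)+\rho(c,a)+i+\rho(b,q),\\
n\geq n_0&\geq\rho(1,c)+\rho(c,b)+i+\rho(a,q).
\end{aligned}
\end{equation}
Adding these and using the triangle inequality gives $\rho(1,c)\leq k$. In particular, $k\geq0$. Symmetrically, a letter that follows $a$ and $b$ in both words lies within $k$ of $q$. Let the projections of $1$ and $q$ to $I$ have distances $p$ and $p'$ from $a$. For $c=1$, Eq.~\eqref{eq:twowalks} says that
\[
k\geq\rho(1,I)+|p-p'|+\rho(q,I)\geq\rho(1,q).
\]
This proves (a), and (b) for the letters that are not linked. The first walk followed by the reverse of the second is closed, has at most $4i+2k$ steps, and visits $a,b,a,b$ in this order. It crosses every edge of $I$ at least four times, so it stays within $k$ of $I$. This proves (b) for the linked letters.

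It remains to add up the weights of all $h$ satisfying (a) and (b). Fix $k$. The colours of $a,b$ and their relative position are prescribed by $e$, up to interchanging the two. So (a) leaves at most $2(i+1)(2d+1)^k$ choices for $(a,b)$.

Fix these as well. The walk crosses each edge of $I$. It does so at least twice unless the edge lies on $[1,q]$, and $[1,q]$ has at most $k$ edges, all inside $N$. Hence at most $2k$ steps use edges outside $I$. Also, at most $8k+16$ edges of $I$ have an endpoint in $N$. So the number of steps that start in $N$ is at most
\[
n-2(i-8k-16)=17k+32 .
\]
All other steps are forced. Indeed, the walk stays in the subtree $N\cup I$ and can turn back only at a stop, so outside $N$ it runs straight along $I$. A step starting in $N$ goes along $I$ in one of two directions, or uses one of at most $2d$ other edges. There are therefore at most $3^{17k+32}(2d)^{2k}$ possible walks.

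The element $h$ is determined by the walk and by the subsets of $Y$ read at its at most $17k+33$ visits to $N$. Two of these subsets must contain the colours of $a$ and $b$, respectively. The sum of $\mu^{\ell(w)}$ over all choices is thus at most $(17k+33)^2\mu^2\kappa^{17k+33}$. Since $3\kappa<180$, Eq.~\eqref{eq:redundant} gives
\[
F(D)-F(D\cup\{e\})\leq2(i+1)\mu^{2i+2}\sum_{k\geq0}(17k+33)^2\,180^{17k+33}\,(2d+1)^{3k}\mu^k .
\]
The series does not depend on $i$, $D$ or $e$. As $\mu\to0$, it tends to $33^2\cdot180^{33}<10^{78}$, and the lemma follows.
\end{proof}

We can now run the greedy expansion, as in \cite[Sec.~4]{FGM}.

\begin{proof}[Proof of Theorem~\textnormal{\ref{thm:all}}]
Let $\lambda$ be large, and choose $U$ and $V$ as in \ref{A1}. As $|Z|$ runs through the positive integers, $F_*$ decreases from $\kappa+\kappa/\mu$ towards $\kappa$. Let $|Z|$ be the least value for which $F_*\leq F(E_0)$. By Lemma~\ref{lem:low}(i), we have $|Z|\geq2$ and $\zeta\to\infty$. Minimality gives
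\[
\frac{\kappa}{\zeta-1}\leq F(E_0)-\kappa<\frac{\kappa}{\zeta/(1+\mu)-1}\leq(1+2\mu)\frac{\kappa}{\zeta-1}.
\]
Combined with Lemma~\ref{lem:low}(i), this shows that $2d\mu\kappa\zeta=1+O(\mu)$, so \ref{A2} holds. It also shows that
\[
0\leq F(E_0)-F_*\leq2\mu\,(F(E_0)-\kappa)\leq5d\mu^2\kappa^2 .
\]

We construct sets $D_0\subseteq D_1\subseteq\cdots$ with $D_i\subseteq E_0\cup\dots\cup E_i$ and
\begin{equation}\label{eq:greedy}
F(D_i)\geq F_*\geq F(D_i\cup E_{i+1}).
\end{equation}
By Lemma~\ref{lem:low}(ii), we can take $D_0=E_0$. Given $D_{i-1}$, add the digits of $E_i$ one at a time, as long as $F$ remains at least $F_*$, and call the result $D_i$. If all of them have been added, then $F(D_i)=F_*$. Otherwise the next digit would take $F$ below $F_*$. In both cases, Lemma~\ref{lem:digit} gives
\begin{equation}\label{eq:gap}
0\leq F(D_i)-F_*\leq M(i+1)\mu^{2i+2}.
\end{equation}
Lemma~\ref{lem:level} then yields Eq.~\eqref{eq:greedy}, and the induction continues.

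Let $D=\bigcup_iD_i$. Every relation of $H_D$ holds in some $H_{D_i}$. So, for each $n$, the balls of radius $n$ in $H_{D_i}$ and $H_D$ agree once $i$ is large. The spheres of all these groups are no larger than those of $H_{D_0}$, so dominated convergence gives $F(D_i)\to F(D)$. By Eq.~\eqref{eq:gap}, we get $F(D)=F_*$.

Proposition~\ref{prop:rate} shows that $\omega(G_D,X\cup A)=\lambda$. Together with Lemma~\ref{lem:low}(iii), it also shows that $\omega(G_D,X'\cup A)\geq\lambda$ for every basis $X'$. By Theorem~\ref{thm:reduction}, no finite generating set has growth rate below $\lambda$. Hence $\omega(G_D)=\lambda$.
\end{proof}

Corollary~\ref{cor:trans} follows, because the half-line $[\lambda_0,\infty)$ contains continuum many numbers, of which only countably many are algebraic.

\section{Finite graphs}\label{sec:finite}

In this section, we apply Lemma~\ref{lem:count} with $Q$ trivial. The resulting values are algebraic, but they reach far below $\lambda_0$. The following is a case of equality in Grigorchuk's inequality \cite{Gri}, and we do not claim it as new. For a comparison between different Coxeter generating sets of an even Coxeter group, see \cite{BB}.

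\begin{prop}\label{prop:racg}
If $\Gamma$ is a finite graph with vertex set $A$, then $\omega(W(\Gamma))=\omega(W(\Gamma),A)$.
\end{prop}

\begin{proof}
Any generating set $S$ spans the abelianization, so $L(S)=A$. By Lemmas~\ref{lem:initial}(ii) and \ref{lem:count}, we have $|B_S(n)|\geq|\{w\colon\ell(w)\leq n\}|$.
\end{proof}

\begin{cor}\label{cor:dense}
The minimal growth rates of finitely generated right-angled Coxeter groups are dense in $[1+\sqrt5,\infty)$.
\end{cor}

\begin{proof}
Let $T$ be a tree on $n$ vertices with spectral radius $\sigma>2$. Let the vertices of $\Gamma$ be the edges of $T$, two of them being adjacent if they are disjoint. The cliques of $\Gamma$ are the matchings $\mathfrak m$ of $T$. By \cite[Ch.~17]{Dav}, the growth series $f$ of $W(\Gamma)$ satisfies
\[
\frac1{f(x)}=\sum_{\mathfrak m}\Big(\frac{-x}{1+x}\Big)^{|\mathfrak m|}.
\]
The characteristic polynomial of a tree is $\chi_T(y)=\sum_{\mathfrak m}(-1)^{|\mathfrak m|}y^{n-2|\mathfrak m|}$. So $1/f(x)=y^{-n}\chi_T(y)$ for $y^2=1+1/x$, and the least positive pole of $f$ is $1/(\sigma^2-1)$. By Pringsheim's theorem and Proposition~\ref{prop:racg}, we get $\omega(W(\Gamma))=\sigma^2-1$. Shearer \cite{She} proved that every real number at least $\sqrt{2+\sqrt5}$ is a limit of spectral radii of finite trees.
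\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The constant $\lambda_0$ could be extracted from the proofs, but we have made no attempt to keep it small. Corollary~\ref{cor:dense} shows that the set of minimal growth rates misses no interval above $1+\sqrt5$. We do not know whether it equals $[1,\infty)$. Theorem~\ref{thm:reduction} needs each generator in $A$ to have a small effect on the growth, so values near $1$ would require a different construction.

The groups in Theorem~\ref{thm:all} are given by infinitely many relations in general. This cannot be avoided, as there are only countably many finitely presented groups. Our argument leaves open whether a finitely presented group can have transcendental minimal growth rate.

\end{document}
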